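\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ex}{\mathbf{E}}

\begin{document}

\title{Planarizing Geometric Graphs in Optimal Time\\ for Any Number of Edge Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that planarizes a geometric graph with $n$ vertices, $k$ edge crossings and $h$ connected components in $O(n+k+h\log h)$ time, in expectation and with high probability. The bound is optimal and holds for every $k$. In particular, the arrangement and trapezoidal decomposition of a self-intersecting polygon can be built in $O(n+k)$ time. This answers, for randomized algorithms, a question asked by Chazelle in 1991. It closes the gap between the $O(n\log^* n+k)$ bound of Clarkson, Cole, and Tarjan and the $O(n+k\log^{(c)}n)$ bound of Eppstein, Goodrich, and Strash. The main tool is a finger search in a hierarchy of planar separators, which locates a sample of the vertices of a long walk without following the walk. Single-source shortest paths and Voronoi diagrams in connected geometric graphs can then also be computed in $O(n+k)$ time.
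\end{abstract}

\section{Introduction}

A \emph{geometric graph} $G=(V,E)$ has distinct points of the plane as its vertices and line segments as its edges. As in~\cite{EGS}, the input lists the edges at each vertex in angular order. We write $n$ for the number of vertices, $k$ for the number of crossing pairs of edges, and $h$ for the number of connected components of the abstract graph. Polygonal chains, polygons with holes, and road networks with overpasses are examples.

The \emph{planarization} of $G$ is the plane graph obtained by turning each crossing into a vertex. To compute it, one must find the crossings and order them along each edge. Deleting one edge per crossing leaves a planar graph, so $|E|\le 3n+k$ and the planarization has size $O(n+k)$. For unrelated segments the problem is as hard as sorting. For a connected graph one may hope for time proportional to the size of the output. We achieve this for three problems:
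\begin{itemize}
\item \emph{Graph planarization}, together with the trapezoidal decomposition of the result.
\item \emph{Polygon planarization}, the special case in which $G$ is a path or a cycle.
\item \emph{Shortest paths and Voronoi diagrams}: given nonnegative edge weights and a set of source vertices, find for each vertex a nearest source and a shortest path from it.
\end{itemize}

\subsection{Previous Related Work}

The arrangement of $m$ arbitrary segments can be built in $O(m\log m+k)$ time, by randomized~\cite{CS} or deterministic~\cite{CE} methods. Chazelle~\cite{Cha} triangulated simple polygons in linear time and asked whether a polygon with $k$ crossings can be handled in $O(n+k)$ time. Simpler linear-time algorithms for the case $k=0$ are due to Amato, Goodrich, and Ramos~\cite{AGR}, who use randomization, and to Dallant and Iacono~\cite{DI}.

Two incomparable bounds were known for Chazelle's question. Clarkson, Cole, and Tarjan~\cite{CCT} obtained $O(n\log^*n+k+h\log h)$ expected time for $h$ chains; see also Seidel~\cite{Sei} for $k=0$. Eppstein, Goodrich, and Strash~\cite{EGS} combined random sampling, planar separators, and Chazelle's algorithm to planarize connected geometric graphs in $O(n+k\log^{(c)}n)$ expected time. Here $c$ is any constant and $\log^{(c)}$ is the $c$-fold iterated logarithm. They asked whether the remaining range of $k$, which includes $k=\Theta(n)$, can also be solved optimally.

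Recently Chan~\cite{Chan} extended their bound to $O(n+h\log h+k\log^{(c)}n)$ expected time for $h$ chains, and gave a deterministic algorithm running in $O(n+h\log h+kn^{\varepsilon})$ time. He records Chazelle's question as still open, and asks for the bound $O(n+k+h\log h)$.

\subsection{Our Results}

We compute the planarization and the trapezoidal decomposition in $O(n+k+h\log h)$ expected time (Theorem~\ref{thm:main}). We then obtain the same bound with probability $1-e^{-\Omega(\log^2 n)}$ (Theorem~\ref{thm:whp}). The terms $n$ and $k$ are needed to write the output. The term $h\log h$ is needed even with randomization, since planarizing one long segment crossed by $h-1$ short ones sorts $h-1$ numbers. We do not obtain a deterministic algorithm.

Like its predecessors, our algorithm builds the trapezoidal decompositions of larger and larger random samples of the edges. The costly step is to locate the next sample in the current decomposition. The algorithms of~\cite{CCT,Sei,EGS} do this by tracing the whole input through the decomposition, at a cost of $\Omega(n)$ per phase. We use the trace only in the analysis. It rarely meets a small separator of the decomposition, so sampled edges that are consecutive along it usually lie in the same small cluster. At sampling rate $p$, a finger search then locates each new edge in $O(\log(1/p))$ amortized time. The resulting costs $O(pn\log(1/p))$, for $p=1/2,1/4,\ldots$, add up to $O(n)$.

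Several ingredients are borrowed. Applying separators to the decomposition of a sample is an idea of Eppstein, Goodrich, and Strash. Point location by separators goes back to Lipton and Tarjan~\cite{LT}, and multilevel versions appear, for example, in~\cite{Bose}. Iacono and Langerman~\cite{IL} studied planar finger search under a different, geometric, measure of proximity. Our sampling estimate is a standard Clarkson--Shor bound~\cite{CS,CCT}. The new step is the amortized search bound of Lemma~\ref{lem:locate} and its use in place of tracing.

We work on a real RAM with random bits, and logarithms are binary. We make the usual general position assumptions: no vertex lies in the relative interior of an edge, no three edges pass through a crossing, and all vertices and crossings have distinct $x$-coordinates. The value of $k$ is not given to the algorithm.

\section{Separator Decompositions}

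Let $D$ be a graph with $M$ vertices. A \emph{separator decomposition} of $D$ is a binary tree whose nodes $\nu$ represent vertex sets $V_\nu$, the root representing all vertices. The set $V_\nu$ is partitioned into a \emph{separator} of size $O(\sqrt{|V_\nu|})$, stored at $\nu$, and the sets of the children of $\nu$. No edge joins the sets of two siblings. Each child's set has size at most $\delta|V_\nu|$, for a constant $\delta<1$. At a leaf, the separator is all of $V_\nu$. Goodrich~\cite{Goo} showed that if $D$ is planar, such a decomposition can be computed deterministically in $O(M)$ time.

For $\rho\ge1$, let $X(\rho)$ be the union of the separators of all nodes with $|V_\nu|>\rho$. Let $\mathcal P(\rho)$ be the partition of the vertices into the following \emph{clusters}: a singleton for each member of $X(\rho)$, and the set $V_\nu$ for each highest node with $|V_\nu|\le\rho$. We need some standard properties of these partitions.

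\begin{lemma}\label{lem:sep}
Each cluster of $\mathcal P(\rho)$ has at most $\rho$ vertices, and adjacent vertices outside $X(\rho)$ lie in the same cluster. If $\rho'\le\rho$, then $\mathcal P(\rho')$ refines $\mathcal P(\rho)$. Moreover, $|X(\rho)|=O(M/\sqrt\rho)$ and $|\mathcal P(\rho)|=O(1+M/\sqrt\rho)$.
\end{lemma}
\begin{proof}
Only the last sentence needs an argument. Fix $i\ge0$ and consider the nodes with $\rho\delta^{-i}<|V_\nu|\le\rho\delta^{-i-1}$. None is an ancestor of another, so their sets are disjoint and there are at most $M\delta^i/\rho$ of them. Their separators have total size $O(M\delta^{i/2}/\sqrt\rho)$. Now sum over $i$, and note that each cluster $V_\nu$ belongs to the root or to a child of one of these nodes.
\end{proof}

\section{Point Location Along a Walk}

Let $\Delta$ be an edge-to-edge triangulation of a simple polygon, with interior vertices allowed. Suppose it has $M$ triangles and $O(1)$ boundary edges. Triangles, and later trapezoids, are closed sets. The dual graph of $\Delta$ is planar and has degree at most three. The triangles containing any one interior point are connected in the dual graph. Consequently:
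\begin{equation}\label{eq:conn}
\text{the triangles that meet a path in the polygon's interior are connected in the dual graph.}
\end{equation}

Consider a collection of polygonal walks in the interior of the polygon. They may cross and retrace one another. We call their segments \emph{steps}, and let $w(t)$ be the number of steps that meet triangle $t$. The final points of $q$ distinct steps are marked as \emph{queries}. For each walk that has a query, we are given its queries in order and a triangle containing its starting point. We must find a triangle containing each query. The algorithm will not look at the rest of the walks.

\paragraph{The hierarchy.}
Compute a separator decomposition of the dual graph. Put $\rho_j=2^{2^j}$, and let $J\ge1$ be least with $\rho_J\ge M$. For $1\le j\le J$ write $X_j=X(\rho_j)$ and $\mathcal P_j=\mathcal P(\rho_j)$. Let $X_0$ consist of all triangles and let $\mathcal P_0$ be the partition into singletons. These partitions are nested, and $\mathcal P_J$ is a single cluster, so they form the levels of a tree. By Lemma~\ref{lem:sep} this tree has size $O(M)$. It is obtained in $O(M)$ time by one traversal of the separator decomposition.

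Let $F_j$ be the set of edges of $\Delta$ that lie on the boundary of the polygon or between two different clusters of $\mathcal P_j$. Each edge of the second kind is a side of a triangle in $X_j$, so
\[
|F_j|=O(1+M/\sqrt{\rho_j}).
\]
We label each edge of $F_j$ with the clusters on its two sides. To obtain $F_j$ from $F_{j-1}$, replace the labels by their parents and discard the edges whose two labels become equal.

For each $j\ge1$ and each cluster $Z\in\mathcal P_j$, take the edges of $F_{j-1}$ that are sides of triangles in $Z$, and preprocess them for vertical ray shooting. For $s$ noncrossing segments this takes $O(s\log s)$ time and gives $O(\log s)$ query time~\cite{ST}. Here $s\le3\rho_j$, so $\log s=O(2^j)$. Each edge is stored at most twice per level, so the total preprocessing time is
\[
O\Big(M+\sum_{j=1}^J 2^j\big(1+M/\sqrt{\rho_{j-1}}\big)\Big)=O(M).
\]

We displace each query $x$ infinitesimally, so that it is interior to a triangle and its upward ray avoids all vertices. To \emph{test} $x$ against $Z$, find the first edge above $x$ among those stored for $Z$. If $x$ lies in a child $Z'$ of $Z$, this is the edge through which the ray first leaves $Z'$, and its lower label is $Z'$. If $x$ lies outside $Z$, then either no edge is found or its lower label is not a child of $Z$, because the ray cannot enter $Z$ without crossing a stored edge. So in $O(2^j)$ time a test either finds the child of $Z$ containing $x$ or reports that $x$ is outside $Z$.

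\paragraph{The search.}
Process the queries of each walk in order. For a query $x$, let $t$ be the triangle found for the previous query, or the given starting triangle if $x$ is the first query. Test $x$ against the ancestors of $t$ at levels $1,2,\ldots$ until a test succeeds. Then descend, with one test per level, to the triangle $t'$ containing $x$.

If the first success is at level $j$, the search takes $O(2^j)$ time. Say that $x$ is \emph{split} at level $j$ if $t$ and $t'$ lie in different clusters of $\mathcal P_j$, and let $\sigma_j$ be the number of such queries. A search that climbs to level $j\ge2$ is split at level $j-1$. Hence all searches together take time
\begin{equation}\label{eq:search}
O\Big(q+\sum_{j=1}^J 2^j\sigma_j\Big).
\end{equation}

\begin{lemma}\label{lem:locate}
For every $W\ge2$, the deterministic algorithm above, including its preprocessing, runs in time
\[
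O\Big(M+q\log W+\frac1{W^2}\sum_{t\in\Delta}w(t)^2\Big).
\]
\end{lemma}
\begin{proof}
Since $\sigma_j\le q$, the levels with $\rho_j\le W^8$ contribute $O(q\log W)$ to~\eqref{eq:search}.

For the other levels, associate with each query the part of its walk since the previous query, or since the start. Each such part has at least one step, and different parts share no steps. Suppose a query is split at level $j$. The triangles meeting its part include $t$ and $t'$, and they are connected by~\eqref{eq:conn}. By Lemma~\ref{lem:sep}, one of them belongs to $X_j$. Writing $\Lambda=\sum_t w(t)^2$ and using the Cauchy--Schwarz inequality, we get
\[
\sigma_j\le\sum_{t\in X_j}w(t)\le\sqrt{|X_j|\,\Lambda}=O\big(\rho_j^{-1/4}\sqrt{M\Lambda}\big).
\]
If $\rho_j>W^8$, then
\[
\rho_j^{-1/4}\sqrt{M\Lambda}\le\rho_j^{-1/8}\sqrt{M\Lambda/W^2}\le\rho_j^{-1/8}\,(M+\Lambda/W^2).
\]
The series $\sum_j2^j\rho_j^{-1/8}$ converges, so these levels contribute $O(M+\Lambda/W^2)$.
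\end{proof}

\section{Trapezoidal Decomposition of a Sample}\label{sec:sample}

\paragraph{Reducing the degree.}
Let $v$ be a vertex of degree $d\ge4$. At most one angle between consecutive edges at $v$ is $\pi$ or more. We can therefore list the neighbors $u_1,\ldots,u_d$ in angular order so that the angle from $u_i$ to $u_{i+1}$ is less than $\pi$ for all $i<d$. Replace $v$ by the path $v_1v_2\cdots v_d$, where $v_i=v+\epsilon(u_i-v)$, and let the edge towards $u_i$ start at $v_i$. Do this at all such vertices simultaneously.

For small $\epsilon>0$ the new edges lie close to $v$, in different wedges, and cross nothing. The number of components, the crossings, their order along the edges, and general position are all preserved. We treat $\epsilon$ as a symbolic infinitesimal. Each geometric test below is the sign of a bounded-degree polynomial in $O(1)$ coordinates, so it still takes constant time.

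The new graph has at least $n$ and at most $n+2|E|=O(n+k)$ vertices, and its planarization yields that of $G$ in linear time. So in describing and analyzing our algorithms we may assume that \emph{$G$ has maximum degree three}. In particular, $|E|\le3n/2$.

\paragraph{Trapezoids.}
Fix an axis-parallel box with $G$ in its interior, and a set $A\subseteq V$ of \emph{anchors}. The \emph{event points} of a set $S\subseteq E$ are the anchors, the endpoints of edges of $S$, and the crossings between edges of $S$. From each event point draw vertical \emph{walls} up and down to the next edge of $S$, or to the box. The edges of $S$ and the walls cut the box into trapezoids, some of which may be triangles. This is the \emph{trapezoidal decomposition} $T(S)$. We store it as a planar map whose vertices are the event points, the ends of the walls, and the corners of the box. Its size is linear in one plus the number of event points.

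For a closed set $U$, let $K(U)$ be the set of edges of $G$ that meet $U$.

\begin{lemma}\label{lem:local}
Let $\tau$ be a trapezoid of $T(S)$. Then $|S\cap K(\tau)|\le8$. If $S'\cap K(\tau)=S\cap K(\tau)$, then $\tau$ is also a trapezoid of $T(S')$.
\end{lemma}
\begin{proof}
An event point in $\tau$ has the least or the greatest $x$-coordinate of $\tau$, since otherwise one of its walls would enter the interior. So $\tau$ contains at most two event points, each on at most three edges. Consider an edge of $S$ that meets $\tau$ and supports neither its top nor its bottom. It avoids the interior, so it either meets the top or bottom edge within $\tau$ or ends on a vertical side. In both cases it contains an event point in $\tau$. This gives at most $2+6$ edges.

For the second claim, $S$ and $S'$ have the same edges and event points within $\tau$. A wall that enters $\tau$, or runs along one of its sides, starts at an event point in $\tau$, because it cannot pass the top or bottom. So the walls within $\tau$ are also the same.
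\end{proof}

A trapezoid may have many neighbors along its top and bottom, so we account for work by pairs of trapezoids. A \emph{pair} of $T(S)$ is $\pi=(\tau,\tau')$, where $\tau$ and $\tau'$ are equal or share a map edge. Put $K(\pi)=K(\tau\cup\tau')$. Assign each map edge to a pair formed by the trapezoids on its two sides, or to $(\tau,\tau)$ if it lies on the box and bounds $\tau$. Two trapezoids share at most one segment. A map vertex inside that segment has degree two, so it is an anchor on a vertical side, and there is at most one such. A side that lies on the box is a single map edge. Thus each pair is assigned $O(1)$ map edges.

\paragraph{Triangles.}
Choose a point inside each trapezoid, say the average of its corners, and join it to all map vertices on the boundary of that trapezoid. Also choose a point outside the box opposite the midpoint of each side, and join it to all map vertices on that side. In linear time this gives a triangulation $\Delta(S)$ with eight boundary edges.

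Each map edge is the base of two triangles, and we assign them to the same pair $\pi$ as their base. Each pair receives $O(1)$ triangles $t$, and each of them satisfies $K(t)\subseteq K(\pi)$.

A \emph{$p$-sample} contains each edge of $G$ independently with probability $p$. Put
\[
\mu(p)=1+|A|+pn+p^2k.
\]
A crossing survives in a $p$-sample $S$ with probability $p^2$, so $T(S)$ has $O(\mu(p))$ pairs in expectation. The next lemma is the moment bound of Clarkson and Shor~\cite{CS} in our setting. We include a proof, which compares two sampling rates in the manner of Chazelle and Friedman~\cite{CF}.

\begin{lemma}\label{lem:moments}
Let $S$ be a $p$-sample with $0<p\le1/2$. Then
\[
\Ex\sum_{\pi}\big(1+p|K(\pi)|\big)^4=O(\mu(p))
\qquad\text{and}\qquad
\Ex\sum_{t\in\Delta(S)}\big(1+p|K(t)|\big)^4=O(\mu(p)),
\]
where the first sum is over the pairs of $T(S)$.
\end{lemma}
\begin{proof}
Call $(\pi,B)$ a \emph{configuration} if, for some $S'\subseteq E$, $\pi$ is a pair of $T(S')$ and $B=S'\cap K(\pi)$. Call it \emph{active} in $S$ if $S\cap K(\pi)=B$. By Lemma~\ref{lem:local}, the active configurations correspond one-to-one to the pairs of $T(S)$, and $b=|B|\le16$.

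Let $z=|K(\pi)|-b$. The configuration is active with probability $f(p)=p^b(1-p)^z$. Since $1-p\le(1-p/2)^2$, we have $f(p)\le2^{16}e^{-pz/2}f(p/2)$. Therefore
\[
\big(1+p|K(\pi)|\big)^4f(p)\le2^{16}(17+pz)^4e^{-pz/2}f(p/2)=O(f(p/2)).
\]
The sum of $f(p/2)$ over all configurations is the expected number of pairs for a $(p/2)$-sample, which is $O(\mu(p))$. This proves the first bound. The second follows from the assignment of triangles to pairs.
\end{proof}

\section{Planarization}

Choose one anchor in each component of $G$, so that $|A|=h$. By depth-first search, find in each component a closed walk that starts at the anchor and traverses every edge exactly twice. The \emph{mark} of an edge is the final point of its first traversal.

Let $L=\lceil\log n\rceil$ and $S_0=E$. For $i=1,\ldots,L$, form $S_i$ by keeping each edge of $S_{i-1}$ with probability $1/2$. Thus $S_i$ is a $2^{-i}$-sample. One pass over the walks lists every set $R_i=S_{i-1}\setminus S_i$ in the order of its marks. All this takes $O(n)$ expected time.

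Build $T(S_L)$ by plane sweep~\cite{BO}. Since $\Ex|S_L|^2=O(1)$, this takes $O(h\log n)$ expected time. Then, for $i=L,L-1,\ldots,1$, transform $T(S_i)$ into $T(S_{i-1})$ by the following \emph{round}.

\begin{enumerate}
\item \emph{Locate.} Build $\Delta=\Delta(S_i)$, and use Lemma~\ref{lem:locate} to locate the marks of the edges of $R_i$. Each walk starts at an anchor, which is a vertex of the map, so a starting triangle is at hand.

\item \emph{Trace the new edges.} For each $e\in R_i$, search the dual graph from the triangle containing its mark, continuing only through triangles that meet $e$. By~\eqref{eq:conn} this finds all such triangles, in constant time each. From them, form the list $R_i\cap K(\tau)$ for every trapezoid $\tau$ of $T(S_i)$.

\item \emph{Subdivide.} In each trapezoid $\tau$, draw by brute force the parts of the new edges that lie in $\tau$, and the parts in $\tau$ of the walls of the new event points in $\tau$. A new wall cannot pass an old edge, so this draws every new wall completely. Join these subdivisions into one planar map by merging, along each old map edge, the vertices created on its two sides.

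\item \emph{Trim.} The map now consists of $T(S_{i-1})$ and the obsolete parts of old walls. Follow each old wall from its event point, and erase everything beyond the first edge of $S_{i-1}$ that it reaches. Suppress the vertices that are no longer event points, ends of walls, or corners of the box.
\end{enumerate}

After the last round we have $T(E)$. Following each edge of $G$ through this map lists its crossings in order.

We now bound the cost of round $i$. Let $p=2^{-i}$. In Step~1 we have $w(t)=2|K(t)|$. Lemma~\ref{lem:locate} with $W=1/p$ bounds the time by
\[
O\Big(i\,|R_i|+\sum_{t\in\Delta}\big(1+p^2|K(t)|^2\big)\Big).
\]
Since $\Ex|R_i|=p|E|$, Lemma~\ref{lem:moments} shows that the expectation is $O(ipn+\mu(p))$.

For the other steps, put $a(\pi)=|R_i\cap K(\pi)|$ for each pair $\pi$ of $T(S_i)$. Step~2 takes $O(\sum_\pi(1+a(\pi)))$ time, since each pair has $O(1)$ triangles.

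In Step~3, a trapezoid met by $a$ new edges is met by at most eight old ones. Its subdivision therefore has size $O((1+a)^2)$ and can be built in $O((1+a)^4)$ time. The merge along a map edge assigned to $\pi$ takes $O((1+a(\pi))^4)$ time, even if we scan both subdivisions in full. Step~4 is linear in the size of the resulting map. So Steps 2--4 take time
\[
O\Big(\sum_\pi\big(1+a(\pi)\big)^4\Big).
\]

Given $S_i$, each edge outside $S_i$ belongs to $R_i$ independently with probability $p/(1-p)\le2p$. Thus $a(\pi)$ is binomial with mean at most $2p|K(\pi)|$, and
\[
\Ex\big[(1+a(\pi))^4\mid S_i\big]=O\big((1+p|K(\pi)|)^4\big).
\]
By Lemma~\ref{lem:moments}, Steps 2--4 take $O(\mu(p))$ expected time.

The expected cost of all rounds is therefore
\[
O\Big(\sum_{i=1}^L\big(h+i2^{-i}n+4^{-i}k\big)\Big)=O(h\log n+n+k).
\]
Finally, $h\log n=h\log h+h\log(n/h)\le h\log h+n$.

If the input had maximum degree three, as a collection of polygons does, then $T(E)$ is already its trapezoidal decomposition, and no triangulation algorithm has been used. Otherwise we undo the degree reduction in the planarization. Its trapezoidal decomposition can then be obtained from Chan's theorem~\cite{Chan}: a plane geometric graph with $N$ vertices and $h$ components can be decomposed deterministically in $O(N+h\log h)$ time. We have proved our main result.

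\begin{theorem}\label{thm:main}
The planarization and the trapezoidal decomposition of a geometric graph with $n$ vertices, $k$ crossings and $h$ connected components can be computed in $O(n+k+h\log h)$ expected time.
\end{theorem}

\section{A High-Probability Bound}

The running time above need not be concentrated, since a few long edges can affect many trapezoids at once. To obtain concentration we cut $G$ into pieces of polylogarithmic size and apply Theorem~\ref{thm:main} to them independently. The cutting follows the sample-and-separate scheme of~\cite{EGS}.

We again assume maximum degree three. Let $\ell=\log n$, with $n$ sufficiently large, and call a probability \emph{negligible} if it is $e^{-\Omega(\ell^2)}$. We interleave our algorithm with the deterministic $O(n\log n+k)$ algorithm of~\cite{CE}, and stop when either finishes. Hence we may assume in the analysis that $k\le n\ell$.

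\paragraph{Choosing a sample.}
Take $A=\emptyset$, $p=\ell^{-10}$ and $p'=\ell^{-5}$. Perform $\lceil\ell^2\rceil$ independent trials, each as follows.
\begin{enumerate}
\item Draw a $p$-sample $S$. Build $\Delta(S)$ by plane sweep, with an ordinary point location structure. Abandon the trial if the number $M$ of triangles exceeds $n/\ell^8$.
\item Draw an independent $p'$-sample $Q$. Compute $y=\sum_{e\in Q}c(e)$, where $c(e)$ is the number of triangles meeting $e$. This needs one point location and one dual search per edge of $Q$.
\end{enumerate}
We generate a sample by drawing the gaps between its successive members, in $O(\ell)$ expected time per gap. A trial is also abandoned after $n/\ell^2$ steps, so all trials together take $O(n)$ time. We keep the completed trial with the smallest $y$. If no trial is completed, we let the deterministic algorithm finish.

Let $Y=\sum_{e\in E}c(e)=\sum_t|K(t)|$. For a trial run without interruption, Lemma~\ref{lem:moments} gives
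\[
\Ex M=O(n/\ell^9),\qquad \Ex Y=O(\mu(p)/p)=O(n),\qquad \Ex y=O(p'n).
\]
Its expected running time is thus $O(n/\ell^4)$. By Markov's inequality, for a suitable constant $C\ge1$, each trial is completed with $y\le Cp'n$ with probability at least $1/2$. So the trial we keep has $y\le Cp'n$, except with negligible probability.

Next fix $S$ with $M\le n/\ell^8$ and $Y\ge n$. Then $y$ is a sum of independent terms in $[0,M]$, with mean $p'Y\ge\ell^3M$. Chernoff's bound gives $\Pr[y<p'Y/2]\le e^{-\ell^3/8}$.

Finally, by Lemma~\ref{lem:local} there are only $n^{O(1)}$ configurations $(\pi,B)$, since $|B|\le16$ and $\pi$ is a pair of $T(B)$. One with $|K(\pi)|\ge\ell^{12}+16$ is active with probability at most $e^{-\ell^2}$. A union bound over configurations and trials now shows that, except with negligible probability, the trial we keep satisfies
\begin{equation}\label{eq:good}
Y\le2Cn\qquad\text{and}\qquad\max_t|K(t)|=O(\ell^{12}).
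\end{equation}
We assume~\eqref{eq:good} from now on. It affects only the running time.

\paragraph{Cutting the graph.}
Locate one vertex of each component in $\Delta(S)$, and trace all of $G$ from these vertices by dual searches. This gives every list $K(t)$ in $O(n+h\ell)$ time. Compute the clusters $\mathcal P(\rho)$ of the dual graph and the set $X=X(\rho)$, for $\rho=\ell^{50}$. By Lemma~\ref{lem:sep}, $|X|=O(n/\ell^{33})$, and so
\[
\sum_{t\in X}\big(1+|K(t)|\big)^2=O(n/\ell^9).
\]
We find the crossings that lie in triangles of $X$ by brute force.

Now delete from the drawing all points in triangles of $X$. This cuts some edges into fragments and creates $O(n/\ell^9)$ new ends, which we find by sorting the deleted intervals along each edge. Retract the new ends by distinct infinitesimal amounts, to restore general position. The result is a geometric graph $H$ with $O(n)$ vertices whose crossings are exactly those not yet found. A component of $H$ either is a component of $G$ or contains a new end. So $H$ has at most $h+O(n/\ell^9)$ components.

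By~\eqref{eq:conn} and Lemma~\ref{lem:sep}, each component of $H$ meets the triangles of only one cluster. Let $H_Z$ be the union of the components in cluster $Z$. Different graphs $H_Z$ are disjoint. Each has $\ell^{O(1)}$ edges, since a triangle $t\notin X$ meets at most one fragment of each edge in $K(t)$.

Planarize each $H_Z$, ignoring isolated vertices, by Theorem~\ref{thm:main} with independent random bits. Interleave each run with a brute-force algorithm, so that it never takes more than $\ell^{O(1)}$ time. The running times are independent and their expectations sum to $O(n+k+h\ell)$. By Chernoff's bound, their sum is $O(n+k+h\ell)$ except with probability $\exp(-n/\ell^{O(1)})$.

It remains to order, along each edge that was cut, its fragments and its crossings in triangles of $X$, and to concatenate the lists. There are $O(n/\ell^9)$ such items, so sorting them takes $O(n)$ time. Chan's deterministic algorithm again supplies the trapezoidal decomposition.

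\begin{theorem}\label{thm:whp}
There is an algorithm for the problem of Theorem~\ref{thm:main} that is always correct and runs in $O(n+k+h\log h)$ time with probability $1-e^{-\Omega(\log^2n)}$.
\end{theorem}

\section{Applications}

Each bound in this section can be achieved in expectation or with high probability.

\subsection{Self-Intersecting Polygons}

A polygonal chain is connected, and the angular order at its vertices is trivial. We obtain the bound that Chazelle asked for.

\begin{corollary}
The arrangement and the trapezoidal decomposition of a polygonal chain with $n$ edges and $k$ crossings can be computed by a Las Vegas algorithm in $O(n+k)$ time.
\end{corollary}

A trapezoidal decomposition of a simple polygon yields a triangulation in linear time~\cite{FM}. So the case $k=0$ of Theorem~\ref{thm:main} is also a new algorithm for triangulating a simple polygon in linear expected time. Unlike those of~\cite{Cha,AGR,DI}, it builds no data structures for subchains.

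\subsection{Single-Source Shortest Paths and Voronoi Diagrams}

We follow the route taken in~\cite{EGS}, and use the result of Henzinger et al.~\cite{HKRS} in the same form. Given a separator decomposition of a bounded-degree graph with nonnegative weights, possibly directed, a shortest path tree can be computed in linear time.

Let $G$ be connected. Reduce its degree as in Section~\ref{sec:sample}, giving the new edges weight zero, and compute the planarization $G'$. Form a graph $G''$ on the vertex set $V(G')\times\{1,2,3\}$ as follows.
\begin{itemize}
\item Each edge $uv$ of $G$ becomes a path from $(u,1)$ to $(v,1)$. At each crossing $x$ on the edge, the path visits $(x,1)$ or $(x,2)$, and the two edges through $x$ use different copies. One link of the path carries the weight of $uv$ and the others have weight zero.
\item The vertices $(v,3)$ carry a copy of $G'$ in which all weights are zero.
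\item For each source $s$ there is an arc of weight zero directed from $(s,3)$ to $(s,1)$.
\end{itemize}
A shortest path tree rooted at any vertex $(v,3)$ gives each vertex of $G$ a nearest source and a shortest path from it. The graph $G''$ has bounded degree and $O(n+k)$ vertices. Each of its edges joins copies of equal or adjacent vertices of $G'$. So replacing every vertex by its three copies turns Goodrich's separator decomposition of $G'$ into one of $G''$.

\begin{corollary}
In a connected geometric graph with $n$ vertices, $k$ crossings and nonnegative edge weights, single-source shortest paths and the Voronoi diagram of any set of vertices can be computed by a Las Vegas algorithm in $O(n+k)$ time. The weights are only added and compared.
\end{corollary}

\section{Conclusions and Future Work}

The randomized complexity of planarizing a geometric graph is $\Theta(n+k+h\log h)$, with no restriction on the number of crossings or components. Two questions remain.
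\begin{itemize}
\item Can the same bound be achieved deterministically? Lemma~\ref{lem:locate} is deterministic, and Theorem~\ref{thm:main} uses randomness only to choose the sets $S_i$, but we do not know how to find suitable sets without it. The weaker deterministic bounds requested in~\cite{EGS} and~\cite{Chan} also remain open.
\item Can the linear-time separator decomposition, the most involved subroutine in our rounds, be replaced by something simpler? This might lead to a practical linear-time triangulation algorithm.
\end{itemize}

\end{document}
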